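\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Uniqueness of signature without regularity assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the iterated integrals of a continuous path in $\R^d$ determine the path up to tree-like equivalence whenever they exist, as limits over piecewise linear interpolations with vanishing mesh. We also prove that they all exist as soon as the L\'evy area does. Nothing is assumed about $p$-variation or modulus of continuity. In particular, simple curves with a L\'evy area are determined by their signatures. The uniqueness theorem holds for paths in free nilpotent groups of any step, and contains the one known for weakly geometric rough paths. It fails for improper integrals, and for limits along a single sequence of partitions: in either sense, every group-like series with non-zero first term is the signature of infinitely many simple planar curves.
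\end{abstract}

\maketitle

\noindent{\small\textit{Keywords}: Uniqueness of signature; L\'evy area; simple curves; rough paths.}

\section{Introduction}

The iterated integrals of a path, collected into a formal tensor series, form its signature. This series goes back to Chen and is the basic object of rough path theory. Its usual constructions, by Young integration or by Lyons' extension theorem \cite{Lyons}, start from the assumption that the path has finite $p$-variation for some $p$. So do the general theorems which recover a path from its signature. We remove this assumption, with two aims:

1. To decide which continuous paths have a signature.

2. To show that the signature determines the path whenever it exists.

Let $\gamma:[0,1]\to\R^d$ be continuous, and let $\gamma^P$ be its piecewise linear interpolation along a partition $P=(t_i)$ of mesh $|P|$. We say that $\gamma$ \emph{has a signature} if the signature $S(\gamma^P)$ converges in every degree as $|P|\to0$, and we call the limit $S(\gamma)$. Convergence in degree two is equivalent to that of
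\[
a_P(\gamma)=\sum_i\gamma_{t_i}\wedge\gamma_{t_{i+1}},
\]
the Riemann--Stieltjes sums for $\int\gamma\wedge\dd\gamma$. If these converge, we say that $\gamma$ \emph{has a L\'evy area}.

The same definition makes sense for a continuous path $X$ in the free nilpotent group $G_N$ of step $N$ over $\R^d$. For $I=[s,t]$ write $X_I=X_s^{-1}X_t$. Regard $P$ as an ordered family of intervals and put
\[
S^P(X)=\prod_{I\in P}\exp(\log X_I),
\]
where $\log X_I$ is a Lie polynomial of degree at most $N$ and the exponential is not truncated. These are the signatures of the piecewise abelian approximations considered in \cite{FL}. We say that $X$ has a signature $S(X)$ if $S^P(X)\to S(X)$ in every degree as $|P|\to0$. For $N=1$ this is the previous definition. For a weakly geometric $p$-rough path, with $N=\lfloor p\rfloor$, it gives the usual signature (see section 2.2). Below, $\pi_K$ denotes truncation at degree $K$.

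\begin{thm}\label{thm:exist}
1. A continuous path in $\R^d$ has a signature if and only if it has a L\'evy area.

2. For all $N$ and $d$ there is an integer $K$ such that a continuous path $X$ in $G_N$ has a signature if and only if $\pi_KS^P(X)$ converges as $|P|\to0$.
\end{thm}

Our proof does not identify the least $K$ when $N\geq2$.

Boedihardjo, Ni and Qian \cite[Theorem 1]{BNQ} proved the following for closed planar curves $\gamma$ with $\gamma_0=0$ and finite $p$-variation, $p<2$. In the Lyndon basis expansion of $\log S(\gamma)$, the coefficient $c_{n,k}(\gamma)$ belonging to the word $\e_1^{\otimes(n+1)}\otimes\e_2^{\otimes(k+1)}$ is $(-1)^k/(n!k!)$ times the integral of $x^ny^k$ against the winding number $\eta(\gamma,\cdot)$. This formula also survives without regularity.

\begin{cor}\label{cor:wind}
Let $\gamma$ be a closed planar curve with $\gamma_0=0$ which has a L\'evy area. As $|P|\to0$, the functions $\eta(\gamma^P,\cdot)$ converge to a compactly supported distribution $\eta_\gamma$. It equals the winding number off the curve, and
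\[
c_{n,k}(\gamma)=\frac{(-1)^k}{n!\,k!}\langle\eta_\gamma,x^ny^k\rangle\qquad(n,k\geq0).
\]
\end{cor}

\section*{Uniqueness of signature}

Chen \cite{Chen} showed that irreducible piecewise regular paths are determined by their signatures. Hambly and Lyons \cite{HL} showed that a path of bounded variation has trivial signature exactly when it is tree-like. The main theorem of \cite{BNQ} states that simple planar curves with finite $p$-variation, $p<2$, are determined by their signatures; simple closed curves were treated in \cite{BG}. The most general result to date is that of Boedihardjo, Geng, Lyons and Yang \cite{BGLY}, who extended the Hambly--Lyons theorem to all weakly geometric rough paths. A short proof for bounded variation paths, part of which carries over to rough paths, was recently given by Schachermayer, Teichmann and Tissot-Daguette \cite{STT}.

For simple curves we need only the hypothesis without which the statement has no meaning.

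\begin{thm}\label{thm:simple}
Let $\gamma,\tilde\gamma$ be simple curves, or simple closed curves, in $\R^d$, each of which has a L\'evy area. Then $S(\gamma)=S(\tilde\gamma)$ if and only if they agree up to a translation and an increasing reparametrisation.
\end{thm}

A \emph{dendrite} is a locally connected metric continuum containing no simple closed curve. A path $X$ is \emph{tree-like} if $X=\psi\circ\phi$, where $\phi$ is a loop in a dendrite and $\psi$ is a map on that dendrite. This is the definition of \cite{BGLY}, since dendrites are the compact $\R$-trees with the metric forgotten. We write $\star$ for concatenation and $\overleftarrow X$ for reversal. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a continuous path in $G_N$ which has a signature. Then $S(X)=1$ if and only if $X$ is tree-like. Consequently, two such paths $X,\tilde X$ have the same signature if and only if $X\star\overleftarrow{\tilde X}$ is tree-like.
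\end{thm}

Theorem \ref{thm:main} contains the theorem of \cite{BGLY} over $\R^d$; for Banach spaces see Remark \ref{rem:banach}. It also covers paths of which no non-zero linear functional has finite $p$-variation, for any $p$, on any interval (Example \ref{ex}).

One may try to go further by asking for convergence along just one sequence of partitions, as is customary for stochastic processes. The next theorem shows that some control over all partitions is then indispensable.

\begin{thm}\label{thm:sharp}
1. Let $\gamma,\tilde\gamma$ be simple curves in $\R^d$ such that $a_P(\gamma)$ and $a_P(\tilde\gamma)$ are bounded over all partitions $P$. Suppose that $S(\gamma^{P_n})$ and $S(\tilde\gamma^{Q_n})$ have the same limit for some partitions with $|P_n|,|Q_n|\to0$. Then $\gamma$ and $\tilde\gamma$ agree up to a translation and an increasing reparametrisation.

2. Let $g$ be any group-like series over $\R^2$ with non-zero term of degree one. There are infinitely many simple planar curves $\gamma$, distinct modulo translation and reparametrisation, which are piecewise linear on $[0,t]$ for every $t<1$ and satisfy $S(\gamma|_{[0,t]})\to g$ as $t\uparrow1$. For each of them, $S(\gamma^{P_n})\to g$ along some partitions with $|P_n|\to0$.
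\end{thm}

The topological outline of our uniqueness proof is not new. Integrating one-forms along truncations of the signature path, erasing loops and approximating by finite trees all come from \cite{BGLY}, and the formulation through degrees is close to \cite{STT}. That outline needs a bound for integrals of smooth one-forms, which until now came from $p$-variation. Our main contribution, Proposition \ref{prop:key}, is such a bound with no regularity. At a given scale the path may take arbitrarily many steps, but existence of the signature limits the total angle between the \emph{lines} carrying consecutive steps, and moving to and fro on one line costs nothing. An early sign of this rigidity is Smirnov's theorem, recalled in \cite[Appendix A]{Koz}, that the pieces of a planar curve for which $\int x\,\dd y$ exists have convex hulls of small area.

The article is arranged as follows.

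In section 2, we set up signatures and the one-forms attached to them.

In section 3, we prove the main estimate, Theorem \ref{thm:exist} and Corollary \ref{cor:wind}.

In section 4, we prove Theorems \ref{thm:simple}, \ref{thm:main} and \ref{thm:sharp}.

\section{Preliminaries}

\subsection{Basic notations}

The facts in this subsection can be found in \cite[Chapter 7]{FV} and \cite{Reu}. Let $T((\R^d))$ be the algebra of formal tensor series in the basis $\e_1,\dots,\e_d$, with the topology of convergence in each degree. We omit the sign $\otimes$, write $\pi^{(k)}$ for the component of degree $k$, and use Euclidean norms $|\cdot|$. Let $G=G_\infty$ be the group of exponentials of Lie series, that is, of group-like series. Let $\g_M$ be the space of Lie polynomials of degree at most $M$, and let $G_M=\pi_MG$. Then $\log:G_M\to\g_M$ is a polynomial diffeomorphism. In formulas about points of $G_M$, truncation is understood. By the shuffle product formula, every polynomial function on $G_M$, viewed on $G$, is the restriction of a linear functional involving finitely many degrees.

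The dilation $\Delta_\lambda$ multiplies degree $k$ by $\lambda^k$. The Carnot--Carath\'eodory metric $\rho$ on $G_M$ is left-invariant, is multiplied by $\lambda$ under $\Delta_\lambda$, and induces the usual topology. Its closed balls $B_R$ about the identity are compact.

A \emph{line} in $G_M$ is a set $\{xe^{ra}:r\in\R\}$ with $0\neq a\in\g_M$. Two distinct points lie on exactly one line. The \emph{polygon} with vertices $x_0,\dots,x_n$ and \emph{sides} $a_i=\log(x_{i-1}^{-1}x_i)$ is the concatenation of the segments $x_{i-1}e^{ra_i}$, $0\le r\le1$. For a one-form $\beta$,
\[
\oint_{x_0,\dots,x_n}\beta
\]
is its integral over this polygon closed up by the segment from $x_n$ to $x_0$. The product $a\wedge b$ is taken in the exterior square of the vector space $\g_M$, so it vanishes exactly when $a$ and $b$ are linearly dependent.

\subsection{Signature}

Let $N\le M\le\infty$. A continuous path $Y$ in $G_M$ is \emph{of order $N$} if
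\[
\sum_{I\in P}\big|\pi^{(k)}\log Y_I\big|\to0\quad\text{as }|P|\to0
\]
for each integer $k$ with $N<k\le M$. A path of order $N$ is also of every higher order. The property is preserved by restriction, reversal and concatenation. A \emph{lift} of a path $X$ in $G_N$ is a continuous path $Y$ in $G_M$ with $Y_0=1$ and $\pi_NY_t=X_0^{-1}X_t$.

\begin{lem}\label{lem:lift}
Let $X$ be a continuous path in $G_N$ and $N\le M<\infty$. Then $\pi_MS^P(X)$ converges if and only if $X$ has a lift $Y$ to $G_M$ of order $N$. This lift is unique and the limit is $Y_1$. In particular, $X$ has a signature if and only if it has a lift $Z$ to $G$ of order $N$, and then $S(X)=Z_1$.
\end{lem}

\begin{proof}
Let $Y$ be a lift of order $N$. We claim that
\begin{equation}\label{eq:compare}
\pi_{M+1}\big(S^P(X)-S^P(Y)\big)\to0 .
\end{equation}
Write $\exp(\log X_I)=\exp(\log Y_I)+\varepsilon_I$. Then $\varepsilon_I$ has no constant term, and $E_P=\sum_I|\pi_{M+1}\varepsilon_I|\to0$. Expand the product $S^P(X)$. Apart from $S^P(Y)$, each term which contributes has between $1$ and $M+1$ factors $\varepsilon_I$. These are separated by products of consecutive factors $\exp(\log Y_I)$, of which only the degrees up to $M$ matter. In those degrees the products are increments of $Y$, and so are bounded. Hence the left side of \eqref{eq:compare} is $O(E_P+\dots+E_P^{M+1})$.

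As $\pi_MS^P(Y)=Y_1$, the limit of $\pi_MS^P(X)$ is $Y_1$. The same argument on $[0,t]$ shows that $Y$ is unique.

For the converse we use induction on $M$. Let $Y$ be the lift to $G_M$, and suppose that $\pi_{M+1}S^P(X)$ converges. Put $W_t=\exp(\log Y_t)\in G_{M+1}$ and $r_I=\pi^{(M+1)}\log W_I$. Elements of top degree are central, so
\[
\pi_{M+1}S^P(Y)=W_1\exp\Big(-\sum_{I\in P}r_I\Big).
\]
By \eqref{eq:compare}, the sums $\sum r_I$ converge. We now use the Saks--Henstock argument. Given $\varepsilon$, choose $\delta$ so that the sums over any two partitions of mesh less than $\delta$ differ by at most $\varepsilon$. Comparing partitions which agree outside an interval $I$, we see that the sums over partitions of $I$ converge to an additive function $R_I$. If $|P|<\delta$, refining only the intervals of a subfamily $\mathcal A\subset P$ gives $|\sum_{I\in\mathcal A}(r_I-R_I)|\le\varepsilon$. Applying this to each coordinate and each sign, we get $\sum_{I\in P}|r_I-R_I|\le C\varepsilon$. In particular $R_{[0,t]}$ is continuous in $t$, and $W_t\exp(-R_{[0,t]})$ is a lift of order $N$.
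\end{proof}

The Lyons extension $Z$ of a weakly geometric $p$-rough path satisfies $|\pi^{(k)}\log Z_I|\le C_k\varpi(I)^{k/p}$ for a control $\varpi$ (see \cite[Chapter 9]{FV}). It is therefore of order $\lfloor p\rfloor$, and our signature is the usual one.

For $a\in\g_M$ put $h(a)=|a-\pi_Na|$. If $Y$ is a path of order $N$ in $G_M$, $M<\infty$, let $\omega(I)$ be the supremum of $\sum_{J\in Q}h(\log Y_J)$ over the partitions $Q$ of $I$. Then
\begin{equation}\label{eq:omega}
\sum_{I\in P}\omega(I)\to0\ \text{ as }|P|\to0,\qquad\omega([0,1])<\infty .
\end{equation}
The first statement is immediate. For the second, fix $P$ with $\sum_{I\in P}\omega(I)\le1$. In any other partition, all but a bounded number of the intervals lie inside intervals of $P$.

\begin{example}\label{ex}
If $x$ has bounded variation and $y$ is any continuous function, then $(x,y)$ has a L\'evy area. For a wilder example, start with a piecewise linear path. On a very short time interval insert a very short edge parallel to $\e_j$, and run along it to and fro any number of times. The path and all the sums $a_P$ change by an arbitrarily small amount, uniformly in $P$ and in the number of runs, because consecutive vertices on one line enter $a_P$ only through the first and the last. Repeat this with summable errors, infinitely often for each $j$ and within each rational interval, leaving earlier vertices undisturbed. The limit has a L\'evy area. If the numbers of runs grow fast enough, no non-zero linear functional of it has finite $p$-variation on any interval, for any $p$.
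\end{example}

\subsection{One-forms}

For $v\in\g_M$, let $E_v$ be the corresponding left-invariant vector field on $G_M$. The map $\e_i\mapsto E_{\e_i}$ extends to an algebra homomorphism $u\mapsto E_u$ from tensor polynomials to differential operators, and the two meanings agree on $\g_M$. Define $\partial_i$ on $T((\R^d))$ by $x=\pi^{(0)}x+\sum_i(\partial_ix)\e_i$. If $y$ has no constant term, then $\partial_i(xy)=x\,\partial_iy$.

For a smooth map $F=(f_1,\dots,f_d):G_M\to\R^d$, define the one-form $\alpha_F$ by
\[
\alpha_F(E_v)=\sum_iE_{\partial_iv}f_i,\qquad v\in\g_M .
\]
This construction is local and commutes with left translations. Integrals of $\alpha_F$ over polygons are a version of the compensated Riemann sums of rough integration, and property 2 below is familiar from Rumin's complex \cite{Rumin}.

\begin{lem}\label{lem:forms}
1. If $\beta$ is a closed one-form on an open set and $f_i=\beta(E_{\e_i})$ there, then $\alpha_F=\beta$ there.

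2. If $v,w$ are homogeneous and $\deg v+\deg w\le M$, then $\dd\alpha_F(E_v,E_w)=0$. On each ball, $\dd\alpha_F$ is bounded by $C\|F\|_{C^{2M-1}}$.

3. If $F$ is polynomial, there is a linear functional $\Lambda$, involving finitely many degrees, with the following property. For $g\in G$, the integral of $\alpha_F$ over the polygon starting at $\pi_Mg$ with sides $a_1,\dots,a_n$ is
\[
\Lambda(ge^{a_1}\cdots e^{a_n})-\Lambda(g).
\]
Every coordinate of degree $M+1$ occurs as such a $\Lambda$.

4. If $q$ is an interior point of a segment $\sigma$, there are $F$ supported in arbitrarily small neighbourhoods of $q$ with $\int_\sigma\alpha_F\neq0$.
\end{lem}

\begin{proof}
1. Locally $\beta=\dd\varphi$, and $\sum_iE_{\partial_iv}E_{\e_i}\varphi=E_v\varphi$.

2. We have $E_v(\alpha_F(E_w))=\sum_iE_{\partial_i(vw)}f_i$. Cartan's formula then gives
\[
\dd\alpha_F(E_v,E_w)=\sum_iE_{\partial_i([v,w]-\pi_M[v,w])}f_i .
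\]

3. Let $\hat f_i$ be a linear functional representing $f_i$ on $G$. Differentiating $\hat f_i(ge^{t_1\e_{j_1}}\cdots e^{t_k\e_{j_k}})$ once in each $t_l$ at zero shows that $\hat f_i(gu)=(E_uf_i)(\pi_Mg)$ for all words $u$. Put $\Lambda(x)=\sum_i\hat f_i(\partial_ix)$. Then
\[
\frac{\dd}{\dd r}\Lambda(ge^{ra})=\sum_i\hat f_i(ge^{ra}\partial_ia),
\]
which is the value of $\alpha_F(E_a)$ at $\pi_M(ge^{ra})$. To obtain the coordinate of a word $u\e_i$, take for $f_i$ the coordinate of $u$, and let the other $f_j$ vanish.

4. Take coordinates near $q$ in which $\sigma$ is the $\tau$-axis. Let $\beta=b(\tau)\dd\tau$, where $b\geq0$ is a narrow bump at $q$. Put $f_i=\chi\beta(E_{\e_i})$, where the cut-off $\chi$ equals $1$ near the part of $\sigma$ on which $b$ is supported, and apply part 1.
\end{proof}

We will repeatedly use that polynomials are dense in $C^m$ on compact sets.

\section{Proof of Theorem \ref{thm:exist}}

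\subsection{Lie polynomials}

We first show that two Lie polynomials are nearly parallel when the high degree terms of their Baker--Campbell--Hausdorff series are small. Part 1 of the next lemma can also be deduced from \cite{BGLY}; for related results see \cite{FLS}. Part 2 is its infinitesimal version.

\begin{lem}\label{lem:bch}
Let $a\neq0$, $b$ and $z$ be Lie polynomials, and let $\lambda\ne0$.

1. If $\log(e^ae^b)$ is a polynomial, then $b\in\R a$.

2. If $w=\frac{\dd}{\dd\varepsilon}\big|_{\varepsilon=0}\log(e^ae^{\lambda a+\varepsilon z})$ is a polynomial, then $z\in\R a$.
\end{lem}

\begin{proof}
We work in $G_M$, with $M$ at least the degree of every polynomial that occurs.

1. By Lemma \ref{lem:forms}(3), the integral of $\alpha_F$ round the triangle $1,e^a,e^ae^b$ vanishes for polynomial $F$, and hence for smooth $F$. If $b\notin\R a$, the midpoint of the first side lies on neither of the other sides. This contradicts Lemma \ref{lem:forms}(4).

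2. Let $D=\operatorname{ad}a$ and $\varphi(x)=(e^x-1)/x$. The formula for the derivative of the exponential gives $e^D\varphi(\lambda D)z=\varphi((1+\lambda)D)w$. Applying $D$, we get
\[
\lambda^{-1}\big(e^{(1+\lambda)D}-e^D\big)z=(1+\lambda)^{-1}\big(e^{(1+\lambda)D}-1\big)w,
\]
where the right side means $Dw$ if $\lambda=-1$. This is a relation
\begin{equation}\label{eq:rel}
\sum_{j=1}^me^{\mu_jD}z_j=0,\qquad\mu_1<\dots<\mu_m,
\end{equation}
among Lie polynomials $z_j$, one of which is $-z/\lambda$. We show that \eqref{eq:rel} forces every $z_j$ to lie in $\R a$. This is clear for $m=1$. For $m>1$ it suffices to treat $z_1$, since a multiple of $a$ can be absorbed into $z_2$.

Put $y_j=e^{\mu_jD}z_j$. Then $\Pi_\varepsilon=e^{\varepsilon y_1}\cdots e^{\varepsilon y_m}=1+O(\varepsilon^2)$ in each degree. Let $\Gamma_\varepsilon$ be the polygon starting at $e^{\mu_1a}$ with sides
\[
\varepsilon z_1,\ (\mu_2-\mu_1)a,\ \varepsilon z_2,\ \dots,\ \varepsilon z_m,\ (\mu_1-\mu_m)a .
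\]
For polynomial $F$ we have $\int_{\Gamma_\varepsilon}\alpha_F=\Lambda(\Pi_\varepsilon e^{\mu_1a})-\Lambda(e^{\mu_1a})$. Thus
\[
\frac{\dd}{\dd\varepsilon}\Big|_{\varepsilon=0}\int_{\Gamma_\varepsilon}\alpha_F=0 .
\]
The left side is continuous in $F$ for the $C^M$ norm, so this holds for all smooth $F$.

Let $\sigma$ be the segment from $e^{\mu_1a}$ to $e^{\mu_2a}$, and let $U$ be a small neighbourhood of its midpoint. For small $\varepsilon$, only two sides of $\Gamma_\varepsilon$ meet $U$. One is $e^{\varepsilon y_1}\sigma$. The other is the last side, which is the translate by $\Pi_\varepsilon$ of a fixed segment. Hence, for all $F$ supported in $U$,
\[
\frac{\dd}{\dd\varepsilon}\Big|_{\varepsilon=0}\int_{e^{\varepsilon y_1}\sigma}\alpha_F=0 .
\]
Apply this to the left translates $F(e^{\varepsilon y_1}\,\cdot)$. We find a smaller neighbourhood $U'$ and $\varepsilon_0>0$ such that $\alpha_F$ has the same integral over $\sigma$ and over $e^{\varepsilon_0y_1}\sigma$ whenever $F$ is supported in $U'$. If $\pi_My_1\notin\R a$, these two segments lie in different cosets of $e^{\R a}$. They are then disjoint, contrary to Lemma \ref{lem:forms}(4). So $\pi_My_1\in\R a$, and $z_1=\pi_Me^{-\mu_1D}y_1\in\R a$.
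\end{proof}

The coordinates of $\pi^{(k)}\log(e^ae^b)$, $k>N$, are polynomial functions of $(a,b)\in\g_N\times\g_N$. By Hilbert's basis theorem, the ideal which they generate is already generated by those with $k\le K$, for some $K=K(N,d)>N$. \emph{We fix this $K$.} When $N=1$ we take $K=2$. This is possible because every term of the series beyond $a+b$ is an iterated bracket containing $[a,b]$.

\begin{lem}\label{lem:angle}
Let $M\geq K$, and let $\mathcal K\subset\g_M\setminus\{0\}$ be compact. There is a constant $C$ such that, for $a,b\in\mathcal K$ and $c=\pi_M\log(e^ae^b)$,
\[
|a\wedge b|\le C\big(h(a)+h(b)+h(c)\big).
\]
\end{lem}

\begin{proof}
The inequality is trivial unless $h(a)$ and $h(b)$ are small. Replacing $a,b$ by $\pi_Na,\pi_Nb$ changes both sides by $O(h(a)+h(b))$. So we may assume that $\mathcal K\subset\g_N\setminus\{0\}$.

If the inequality fails, there are $a_n\to a$ and $b_n\to b$ in $\mathcal K$, with $a_n\wedge b_n\neq0$, such that
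\begin{equation}\label{eq:small}
\pi^{(k)}\log(e^{a_n}e^{b_n})=o(|a_n\wedge b_n|)
\end{equation}
for $N<k\le K$. By the choice of $K$, this holds for every $k>N$. Lemma \ref{lem:bch}(1) gives $b=\lambda a$ with $\lambda\neq0$. Write $b_n=\lambda_na_n+\varepsilon_nz_n$, where $z_n$ is a unit vector orthogonal to $a_n$ and $\varepsilon_n=|a_n\wedge b_n|/|a_n|\to0$. We may assume that $z_n\to z$. As $\log(e^{a_n}e^{\lambda_na_n})$ has degree at most $N$, dividing \eqref{eq:small} by $\varepsilon_n$ shows that the series $w$ of Lemma \ref{lem:bch}(2) has no terms of degree above $N$. Hence $z\in\R a$. This is impossible for a unit vector orthogonal to $a$.
\end{proof}

\subsection{Integrals over polygons}

For a one-form $\beta$ on $G_M$, let $\|\dd\beta\|_R$ be the supremum on $B_R$ of $|\dd\beta(E_v,E_w)|$ over unit vectors $v,w$. The point of the next lemma is that its constant does not depend on the number of sides.

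\begin{lem}\label{lem:fill}
For each $R$ there are $R'$ and $C$ such that the following hold for all smooth one-forms $\beta$ and all polygons with vertices in $B_R$.

1. If $a,b$ are two sides of a triangle, the integral of $\beta$ round it is at most $C\|\dd\beta\|_{R'}|a\wedge b|$ in absolute value.

2. If the polygon $x_0,\dots,x_n$ has non-zero sides $a_1,\dots,a_n$, then
\[
\Big|\oint_{x_0,\dots,x_n}\beta\Big|\le C\|\dd\beta\|_{R'}\,\theta,\qquad\theta=\sum_{i=1}^{n-1}\frac{|a_i\wedge a_{i+1}|}{|a_i||a_{i+1}|}.
\]
\end{lem}

\begin{proof}
1. Label the vertices $x,xe^a,xe^ae^b$, and let $\sigma(r)=\log(e^ae^{rb})\in\g_M$. The triangle bounds the surface $xe^{s\sigma(r)}$, $0\le r,s\le1$. By the Baker--Campbell--Hausdorff formula,
\[
\sigma(r)=a+rb+O(|a\wedge b|),\qquad\sigma'(r)=b+O(|a\wedge b|).
\]
So $\sigma\wedge\sigma'=O(|a\wedge b|)$. The surface therefore has area $O(|a\wedge b|)$, and Stokes' theorem applies.

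2. Choose the signs of $u_i=\pm a_i/|a_i|$ so that $\langle u_i,u_{i+1}\rangle\geq0$. Then $\sum|u_i-u_{i+1}|\le\sqrt2\,\theta$. Suppose first that $\theta\le\theta_0$, a small constant.

We choose a point $p_i$ on the line through $x_{i-1}$ and $x_i$, as follows. Put $p_1=x_0$. Given $p_i$, write $p_i=x_ie^{t_iu_i}$ and put $p_{i+1}=x_ie^{t_iu_{i+1}}$. As long as $p_i\in B_{R+1}$, the number $t_i$ is bounded, and
\[
|\log(p_i^{-1}p_{i+1})|\le C|u_i-u_{i+1}| .
\]
If $\theta_0$ is small, it follows by induction that all the $p_i$ lie in $B_{R+1}$. With the convention $p_{n+1}=p_1$, we also get $\sum_{i=1}^n|\log(p_i^{-1}p_{i+1})|\le C\theta$.

Since $x_{i-1},p_i,x_i$ lie on one line, the integral from $x_{i-1}$ to $x_i$ may be split at $p_i$. Regrouping gives
\[
\oint_{x_0,\dots,x_n}\beta=\sum_{i=1}^n\Big(\oint_{p_i,x_i,p_{i+1}}\beta+\oint_{p_1,p_i,p_{i+1}}\beta\Big).
\]
Both triangles in the $i$th term have a side joining $p_i$ to $p_{i+1}$. Part 1 now gives the result.

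For general $\theta$, group the sides into consecutive blocks, each as long as possible subject to its own $\theta$ being at most $\theta_0$. The number $m$ of blocks satisfies $m-1\le\theta/\theta_0$. The closed polygon is the sum of the closed polygons of the blocks and of $m-1$ triangles, and each triangle contributes $O(\|\dd\beta\|_{R'})$.
\end{proof}

We can now prove the main estimate.

\begin{prop}\label{prop:key}
Let $M\geq K$. For each $R$ there are $R'$ and $C$ with the following property. Let $y_0,\dots,y_n\in B_R\subset G_M$, and put
\[
\omega=\max_{0\le i_0<\dots<i_q\le n}\ \sum_{m=1}^qh\big(\log(y_{i_{m-1}}^{-1}y_{i_m})\big).
\]
Then, for all smooth $F$,
\[
\Big|\oint_{y_0,\dots,y_n}\alpha_F\Big|\le C\,\omega\,\|F\|_{C^{2M-1}(B_{R'})}.
\]
\end{prop}

\begin{proof}
Take $R'$ large and normalise $\|F\|_{C^{2M-1}(B_{R'})}\le1$. For the points $y_i,\dots,y_j$, let $A(i,j)$ be the integral over their closed polygon, $\delta(i,j)$ their $\rho$-diameter, and $\omega(i,j)$ the quantity corresponding to $\omega$. Note that $\omega(i,j)$ is superadditive.

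Consider a set of vertices of diameter at most $\delta$, where $0<\delta\le2R$, and let $x$ be one of them. The map $g\mapsto x\Delta_\delta g$ preserves lines and pulls these vertices back into $B_1$. This multiplies the values of $h$ by at most $C\delta^{-M}$. By Lemma \ref{lem:forms}(2), the pull-back of $\dd\alpha_F$ is $O(\delta^{M+1})$ on the ball needed in Lemma \ref{lem:fill}. One power of $\delta$ is therefore gained. We use this in two cases.

(a) \emph{Triangles.} Take three of the points $y_i,\dots,y_j$, of diameter $\delta>0$. Two of the three distances between them are at least $\delta/2$. After rescaling, the corresponding sides lie in a fixed compact subset of $\g_M\setminus\{0\}$. By Lemmas \ref{lem:angle} and \ref{lem:fill}(1), the integral round the triangle is $O(\delta\,\omega(i,j))$.

(b) \emph{Polygons with long sides.} Let $\delta=\delta(i,j)>0$, and take a subsequence of $y_i,\dots,y_j$ whose consecutive distances are at least $\delta/4$. After rescaling, apply Lemma \ref{lem:angle} to each pair of consecutive sides. The index intervals spanned by these pairs form two non-overlapping families, so $\theta\le C\delta^{-M}\omega(i,j)$. By Lemma \ref{lem:fill}(2), the integral over the closed polygon is $O(\delta\,\omega(i,j))$.

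We now prove, by induction on $j-i$, that
\[
|A(i,j)|\le C_0\,\delta(i,j)\,\omega(i,j).
\]
We may assume that $\delta=\delta(i,j)>0$. Put $i_0=i$. Let $i_{m+1}$ be the first index in $(i_m,j]$ with $\rho(y_{i_m},y_{i_{m+1}})\geq\delta/4$, and let $i_q$ be the last index so obtained. Then
\begin{align*}
A(i,j)={}&\sum_{m<q}A(i_m,i_{m+1}-1)+A(i_q,j)\\
&+\sum_{m<q}\oint_{y_{i_m},y_{i_{m+1}-1},y_{i_{m+1}}}\alpha_F+\oint_{y_{i_0},y_{i_1},\dots,y_{i_q}}\alpha_F+\oint_{y_i,y_{i_q},y_j}\alpha_F .
\end{align*}
By (a), (b) and superadditivity, the second line is at most $C_1\delta\,\omega(i,j)$ in absolute value, with $C_1$ independent of $C_0$. Each range of indices in the first line has diameter at most $\delta/2$, and is therefore a proper subrange. So the first line is at most $\frac12C_0\delta\,\omega(i,j)$. Taking $C_0=2C_1$ closes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exist}}

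\begin{proof}[Proof of Theorem \ref{thm:exist}]
Since $K=2$ for $N=1$, it suffices to prove part 2. Suppose that $\pi_KS^P(X)$ converges. By Lemma \ref{lem:lift}, $X$ has a lift to $G_K$ of order $N$. We show that a lift $Y$ to $G_M$ of order $N$, with $M\geq K$, extends to one to $G_{M+1}$.

Let $Q$ refine $P$. By Lemma \ref{lem:forms}(3), each coordinate of degree $M+1$ of $S^Q(Y)-S^P(Y)$ has the form $\sum_{I\in P}\oint\alpha_F$ for a fixed $F$. Here the $I$th integral is over the closed polygon with vertices $Y_t$, for the points $t$ of $Q$ in $I$. By Proposition \ref{prop:key}, this sum is $O(\sum_{I\in P}\omega(I))$, which tends to zero by \eqref{eq:omega}. Passing to common refinements, we see that $\pi_{M+1}S^P(Y)$ is Cauchy. Lemma \ref{lem:lift} gives a lift of $Y$ to $G_{M+1}$ of order $M$, and this lift is then of order $N$.

By induction $X$ has a lift to $G$ of order $N$, and so it has a signature.
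\end{proof}

For polygons in $\R^d$ the main estimate takes the following form. The \emph{area} of a closed polygon with vertices $x_i$ is $\frac12\sum x_i\wedge x_{i+1}$.

\begin{lem}\label{lem:green}
For each $R$ there are $R'$ and $C$ with the following property. Let $\Gamma$ be a closed polygon in $\{|x|\le R\}\subset\R^d$. Suppose that every closed polygon formed by a subsequence of its vertices has area of norm at most $R$. Then
\[
\Big|\int_\Gamma\sum_if_i\,\dd x^i\Big|\le C\|F\|_{C^3(|x|\le R')}.
\]
\end{lem}

\begin{proof}
Translate $\Gamma$ to start at $0$. Take $N=1$ and $M=2$, and let $y_j\in G_2$ be the truncated signature of $\Gamma$ up to its $j$th vertex. These points lie in a ball depending only on $R$. The degree two part of $\log(y_i^{-1}y_j)$ is the area of the closed polygon with vertices $x_i,\dots,x_j$. A sum of such areas over non-overlapping ranges is the area of $\Gamma$, less the area after the interior vertices of these ranges are deleted. Treating each coordinate and sign separately, we get $\omega\le CR$.

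Regard $F$ as a function on $G_2$. The integral of $\alpha_F$ over the polygon $y_0,\dots,y_n$ is the integral to be estimated, and the closing segment contributes $O(\|F\|_{C^1})$. Now apply Proposition \ref{prop:key}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wind}]
The area of $\gamma^P$ differs from the L\'evy area by at most $C\omega([0,1])$, where $\omega$ is associated with the lift to $G_2$. So Lemma \ref{lem:green} applies to all the polygons $\gamma^P$ with the same $R$. By Green's theorem,
\[
\Big|\int_{\R^2}f\,\eta(\gamma^P,\cdot)\Big|\le C\|f\|_{C^3(|x|\le R')}.
\]
By \cite[Theorem 1]{BNQ}, the stated formula holds for $\gamma^P$. By Theorem \ref{thm:exist}, $c_{n,k}(\gamma^P)\to c_{n,k}(\gamma)$. Hence $\int f\eta(\gamma^P,\cdot)$ converges for polynomial $f$, and so for all smooth $f$, and the formula passes to the limit. Finally, on a compact set disjoint from the curve, $\eta(\gamma^P,\cdot)=\eta(\gamma,\cdot)$ once $|P|$ is small.
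\end{proof}

\section{Uniqueness of signature}

\subsection{Proofs of Theorems \ref{thm:simple} and \ref{thm:main}}

Call a loop $Z$ in a metric space \emph{null} if $\vartheta\circ Z$ has degree zero for every continuous map $\vartheta$ from the image of $Z$ to the unit circle in $\mathbb C$.

\begin{prop}\label{prop:null}
Every loop of order $N$ in $G$ is null.
\end{prop}

\begin{proof}
Let $Z$ be the loop and $\vartheta$ a map as above. By the Stone--Weierstrass theorem there are $M\geq K$ and a complex polynomial $f$ on $G_M$ with $|f\circ\pi_M-\vartheta|<\frac12$ on the image of $Z$. Put $Y=\pi_MZ$. The form $\beta=\dd\arg f$ is smooth and closed near the image of $Y$. By Lemma \ref{lem:forms}(1), there is a smooth $F$ with $\alpha_F=\beta$ near this image.

Let $Y^P$ be the closed polygon with vertices $Y_{t_i}$. It converges uniformly to $Y$. So, for small $|P|$,
\[
\int_{Y^P}\alpha_F=2\pi\deg(\vartheta\circ Z).
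\]
On the other hand, $Z$ is of order $M$, so Lemma \ref{lem:lift} gives $S^P(Y)\to Z_0^{-1}Z_1=1$. By Lemma \ref{lem:forms}(3), $\int_{Y^P}\alpha_{F'}\to0$ for every polynomial $F'$. Proposition \ref{prop:key} and \eqref{eq:omega}, applied to $F-F'$, now yield
\[
2\pi|\deg(\vartheta\circ Z)|\le C\,\omega([0,1])\,\|F-F'\|_{C^{2M-1}(B_{R'})}.
\]
The right side can be made arbitrarily small.
\end{proof}

By an \emph{arc} we mean a non-constant path $A$ which is constant on $[u,v]$ whenever $A_u=A_v$. There is then a homeomorphism $\tau$ from its image to $[0,1]$ such that $\tau\circ A$ is non-decreasing.

\begin{lem}\label{lem:arc}
Let $A$ be an arc and $B$ a path with the same initial and final points. If the loop $A\star\overleftarrow B$ is null, then the image of $B$ contains that of $A$.
\end{lem}

\begin{proof}
Otherwise $\tau^{-1}[s,t]$ misses $B$ for some $s<t$. Put $\vartheta=\exp(2\pi i(\tau-s)/(t-s))$ on this set, and $\vartheta=1$ on the rest of the two images. This map is continuous and gives degree one.
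\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
The signature is clearly unchanged by translations and increasing reparametrisations. Conversely, let $Z,\tilde Z$ be the lifts of $\gamma,\tilde\gamma$ to $G$ of order $1$, which exist by Theorem \ref{thm:exist} and Lemma \ref{lem:lift}. They are injective. Indeed, by the first degree terms, the only possible coincidence is $Z_0=Z_1$. Then $Z$ would be a simple closed curve, which is not null, contrary to Proposition \ref{prop:null}.

If $S(\gamma)=S(\tilde\gamma)$, then $Z$ and $\tilde Z$ have the same endpoints. By Proposition \ref{prop:null} and Lemma \ref{lem:arc}, they have the same image. So $\tilde Z=Z\circ r$ for an increasing homeomorphism $r$ of $[0,1]$. Taking first degree terms finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z$ be the lift of $X$ to $G$ of order $N$, and suppose that $Z_1=1$. Since $X=X_0\,\pi_NZ$, it is enough to show that the image $\mathcal T$ of $Z$ is a dendrite. It is a locally connected metric continuum. We show that any two points $a\neq b$ of $\mathcal T$ are separated by a third point, which rules out simple closed curves.

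Say $a=Z_s$ and $b=Z_t$, with $s<t$. We first erase loops. Consider the closed sets $H\subset[s,t]$ which contain $s$ and $t$ and satisfy $Z_u=Z_v$ for each gap $(u,v)$ of $H$. The intersection of a chain of such sets is another such set, because each of its gaps is an increasing union of gaps. So there is a minimal $H$. Let $A$ equal $Z$ on $H$ and be constant on the closure of each gap. Then $A$ is continuous, and by minimality it is an arc from $a$ to $b$. Every non-trivial increment $A_I$ equals $Z_J$ for some interval $J\subset I$. Hence $A$ is of order $N$.

Let $c$ be a point of $A$ other than $a$ and $b$. Call a \emph{route} any finite concatenation of pieces of $Z$ or $\overleftarrow Z$ with matching endpoints. Routes are of order $N$. By Proposition \ref{prop:null} and Lemma \ref{lem:arc}, every route from $a$ to $b$ passes through $c$. Let $U$ be the set of points joined to $a$ by routes avoiding $c$, and let $V=\mathcal T\setminus(U\cup\{c\})$. Then $a\in U$ and $b\in V$. The preimages of $U$ and $V$ under $Z$ are unions of components of the open set $Z^{-1}(\mathcal T\setminus\{c\})$. As $Z:[0,1]\to\mathcal T$ is a quotient map, $U$ and $V$ are open. Thus $c$ separates $a$ from $b$.

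Conversely, let $X=\psi\circ\phi$ be tree-like, and let $P$ be a partition. The points $\phi(t_i)$ span a finite tree. Let $W$ consist of these points and the branch points of that tree. Add to $P$ the successive times at which $\phi$ reaches a point of $W$ different from the last one visited. By uniform continuity there are finitely many. A path in a dendrite covers the arc between its endpoints. So, along the refined partition $Q$, the loop $\phi$ performs a closed walk on the finite tree with vertex set $W$, each step being a pause or a move along one edge. The factors of $S^Q(X)$ for the two directions of an edge are mutually inverse. Cancelling them in turn gives $S^Q(X)=1$. As $|Q|\le|P|$ is arbitrarily small, $S(X)=1$.

Finally, by Lemma \ref{lem:lift}, the path $X\star\overleftarrow{\tilde X}$ has the signature $S(X)S(\tilde X)^{-1}$.
\end{proof}

\begin{rem}\label{rem:banach}
Let $X$ be a continuous path in the step $N$ group over a Banach space $V$. Suppose that its images under all bounded linear maps $V\to\R^d$, $d\geq1$, have signatures, and that these maps separate the values of $X$. Then all these signatures are trivial if and only if $X$ is tree-like. To see this, take for $Z$ the product of the lifts of all the images. Its range is a Hausdorff continuous image of $[0,1]$, and so is metrisable. Finitely many linear maps can be combined into one, so the proof of Proposition \ref{prop:null} still applies. The proof of Theorem \ref{thm:main} is then unchanged.
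\end{rem}

\subsection{Sharpness of the hypothesis}

\begin{proof}[Proof of Theorem \ref{thm:sharp}, part 1]
After a translation, the two curves have the same endpoints. The closed polygons
\[
\Gamma_n=\gamma^{P_n}\star\overleftarrow{\tilde\gamma^{Q_n}}
\]
satisfy $S(\Gamma_n)\to1$, so the integral over $\Gamma_n$ of any polynomial one-form tends to zero. They also satisfy the hypothesis of Lemma \ref{lem:green} with a fixed $R$. Hence the integral of any smooth one-form tends to zero. Using the forms $\dd\arg f$ as in Proposition \ref{prop:null}, we see that $\gamma\star\overleftarrow{\tilde\gamma}$ is null. By Lemma \ref{lem:arc}, the two simple curves have the same image, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}, part 2]
The curve will run from $-\pi^{(1)}g$ to the origin, spiralling round thinner and thinner regions. Call a simple polygon $\Gamma$ \emph{admissible} if it starts at $-\pi^{(1)}g$, ends at a point $p$ of the negative $x$-axis, and misses the segment $(p,0]$. Its \emph{value} is $v=S(\Gamma)e^{-p}$, so that $\pi^{(1)}v=\pi^{(1)}g$. Fix $k\geq1$. In Steps 1 and 2 all series are truncated at degree $k+1$.

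\emph{Step 1: a spanning arc.} Let $\sigma$ be the graph of a piecewise linear function $\varphi$ on $[0,l]$ with $\varphi(0)=0$, and put
\[
Y(x)=\operatorname{Ad}\big(S(\sigma|_{[0,x]})\big)[\e_1,\e_2].
\]
We can choose $\sigma$ so that the $Y(x)$ span the ideal $\mathfrak i\subset\g_{k+1}$ generated by $[\e_1,\e_2]$. This ideal consists of all elements with no term of degree one. Indeed, a linear functional which vanishes on all products of factors $e^{t(\e_1\pm\e_2)}$, $t>0$, vanishes on all words. So the images of $[\e_1,\e_2]$ under the adjoint action of these products span $\mathfrak i$. As $\operatorname{Ad}(S(\sigma))$ is invertible on $\mathfrak i$, a span which is still proper can be enlarged by prolonging $\sigma$.

Scaling $\sigma$ preserves the spanning property, so $\sigma$ may be as short as we like. Every element of $\mathfrak i$ is then $\zeta(w_+)-\zeta(w_-)$ for positive piecewise linear functions $w_\pm$, where
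\[
\zeta(w)=\int_0^lw(x)Y(x)\,\dd x .
\]

\emph{Step 2: spirals.} Let $\Gamma$ be admissible, with value $v$, and disjoint from $\sigma$. Extend $\varphi$ and a positive piecewise linear $w$ by constants outside $[0,l]$, and put
\[
J_\kappa=\{(x,y):-\kappa^2<x<l+\kappa^2,\ |y-\varphi(x)|<\kappa w(x)/2\}.
\]
These regions are strictly nested and shrink to $\sigma$ as $\kappa\downarrow0$. Consider the loop which goes from $0$ to $(-\kappa^2,0)$, anticlockwise round $\partial J_\kappa$, and back to $0$. In each degree its signature is polynomial in $\kappa$. The first variation formula for the signature shows that it equals $1+\kappa\zeta(w)+O(\kappa^2)$.

For large $n$, take $\kappa_1>\dots>\kappa_n$ in $[n^{-1},n^{-1}+n^{-2}]$. Prolong $\Gamma$ along the axis to $\partial J_{\kappa_1}$, and go round this boundary in a chosen direction. Just before closing up, cut across to a point of the axis just inside it. Continue along the axis to $\partial J_{\kappa_2}$, and repeat until $n$ turns are made. If the cuts are short enough, the result is again admissible and disjoint from $\sigma$, and its value after $j$ turns is
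\[
v\exp\big(\pm j\zeta(w)/n\big)+O(1/n).
\]

Now let $\zeta=\zeta(w_+)-\zeta(w_-)$ be any element of $\mathfrak i$. Perform this construction alternately with $w_+/m$ anticlockwise and with $w_-/m$ clockwise, $m$ times each, with $m$ large. By the Lie--Trotter formula, we obtain an admissible prolongation of $\Gamma$ whose value is as close as we like to $ve^\zeta$. The values after the individual turns are as close as we like to $\{ve^{r\zeta}:0\le r\le1\}$. At any intermediate time, the signature is the latest such value multiplied by the signature of a path of length at most $|p|+3\,\mathrm{length}(\sigma)$.

\emph{Step 3: iteration.} Start from any admissible $\Gamma_1$ ending within distance $1$ of the origin. Suppose that $\Gamma_k$ ends within $1/k$ of the origin, and that its value satisfies
\[
|\pi_k\log(v_k^{-1}g)|\le1/k .
\]
This holds for $k=1$. Choose $\sigma$ as in Step 1, of length less than $1/k$ and disjoint from $\Gamma_k$. Apply Step 2 with $\zeta=\pi_{k+1}\log(v_k^{-1}g)$ and with errors less than $1/k$, small enough that the new polygon $\Gamma_{k+1}$ satisfies the same conditions with $k+1$ in place of $k$.

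The part added at stage $k$ lies within $O(1/k)$ of the origin. In each fixed degree, the signature up to any of its points is $g+O(1/k)$. The union of the $\Gamma_k$, completed by the origin, is therefore a simple curve $\gamma$ with $S(\gamma|_{[0,t]})\to g$. Varying $\Gamma_1$ gives infinitely many such curves.

Finally, let $t_n\uparrow1$. Let $P_n$ have last interval $[t_n,1]$, have mesh $1-t_n$, and contain all the vertex times before $t_n$. Then
\[
S(\gamma^{P_n})=S(\gamma|_{[0,t_n]})\,e^{\gamma_1-\gamma_{t_n}}\to g .\qedhere
\]
\end{proof}

\end{document}
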